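\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RN{\mathbb{R}^N}
\def\calM{\mathcal{M}}
\def\e{\varepsilon}
\def\bu{\bar{u}}
\def\bz{\bar{z}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title[Very fast diffusion equations]{Extinction and smoothing\\ for very fast diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study nonnegative solutions in $\RN$ of the fast diffusion equation $\partial_tu=\Delta u^m$, $0<m\le (N-2)/N$, and of the $p$-Laplace equation $\partial_tu=\Delta_pu$, $1<p\le 2N/(N+1)$.
In these ranges a solution may vanish in finite time, and an integrable solution may stay unbounded.
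We give necessary and sufficient conditions on the initial function for both phenomena.
Below the critical exponent, the solution vanishes in finite time if and only if the initial function is dominated by a Riesz capacity, and the best constant determines the extinction time up to a fixed factor.
A small-scale version of the condition determines, in the same sense, the time at which an integrable solution becomes bounded.
At the critical exponent, where $L^1(\RN)$ is scale invariant, all data in $L(\log L)^q$ become bounded immediately if and only if $q\ge (N-2)/2$ for the first equation and $q\ge (N-1)/2$ for the second.
The proofs apply a supersolution method to the Riesz potential of the solution; at the critical exponent, the supersolution is built by adapting a computation of Miyamoto for the doubly critical semilinear heat equation.
\end{abstract}
\maketitle

\section{Introduction and main results}
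We are concerned with the Cauchy problem
\begin{equation}\label{P}
\begin{cases}
\partial_tu=\Delta_p(u^m) & \textrm{in}\ \RN\times(0,\infty),\\
u(x,0)=\phi(x) & \textrm{in}\ \RN,
\end{cases}
\end{equation}
where $\Delta_pv:=\operatorname{div}(|\nabla v|^{p-2}\nabla v)$ and $0\le\phi\in L^1_{\rm loc}(\RN)$, in the two cases
\[
\textrm{(F)}\quad p=2,\ 0<m<1,\qquad\qquad \textrm{(P)}\quad m=1,\ 1<p<2.
\]
We set
\[
\kappa:=m(p-1),\qquad \theta:=\frac1\kappa,\qquad \theta':=\frac{1}{1-\kappa},\qquad q_c:=\frac{N}{p\theta'}.
\]
If $u$ solves the equation, then so does $\lambda^{p\theta'}u(\lambda x,t)$, and $L^{q_c}(\RN)$ is the Lebesgue space invariant under this scaling.
When $q_c<1$, integrable data become bounded at once and keep their mass.
Throughout the paper we assume $q_c\ge1$.
This means $m\le (N-2)/N$ in case (F) and $p\le 2N/(N+1)$ in case (P), and it implies $p<N$.

For $q_c>1$ a solution can vanish identically after a finite time.
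B\'enilan-Crandall~\cite{BC81a} and Herrero-V\'azquez~\cite{HV81} proved this for $\phi\in L^{q_c}(\RN)$.
The following conditions are known.
\begin{proposition}\label{known}
Let $q_c>1$.\\
(i)(Sufficient condition) If $\phi$ belongs to the Marcinkiewicz space $L^{q_c,\infty}(\RN)$, then $u(t)=0$ for $t\ge C\|\phi\|_{q_c,\infty}^{1-\kappa}$.\\
(ii)(Necessary condition) If $u(T)=0$, then $\int_{B(x,r)}\phi\,dy\le CT^{\theta'}r^{N-p\theta'}$ for every ball $B(x,r)$.
\end{proposition}
See V\'azquez~\cite[Chapters~5 and~11]{V06} for (i).
Part (ii) follows from the local mass estimates of \cite{HP85,DH90}; see also \cite{V06,BV10,BIV10}.
The first condition is not necessary and the second is not sufficient (Remark~\ref{R1}).
The question of which data lead to extinction is discussed in \cite[Chapter~5]{V06}, and to our knowledge it has remained open.

There is a similar gap for smoothing.
If $\phi\in L^q(\RN)$ with $q>q_c$, then $u(t)$ is bounded for every $t>0$.
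For $q_c>1$, the explicit solution $c(T-t)_+^{\theta'}|x|^{-p\theta'}$ shows that boundedness can be delayed.
For $q_c=1$ the space $L^1(\RN)$ is scale critical, but integrable data need not become bounded.
We call this case doubly critical, by analogy with the semilinear heat equation.
See \cite{V06,BV10,BIV10} for these facts.

In this paper we close both gaps, for both equations. Table~1 summarizes the outcome.
\begin{table}[t]
\begin{tabular}{|c||c|c|c|}
\hline
 & $q_c<1$ & $q_c=1$ & $q_c>1$\\
\hline\hline
extinction & never & never & iff $E_\infty(\phi)<\infty$\\
($\phi\ne0$) & & & Thm.~\ref{A}\\
\hline
immediate smoothing & always & iff $E_0(\phi)=0$ & iff $E_0(\phi)=0$\\
($\phi\in L^1$) & & Thms.~\ref{B}, \ref{C} & Thm.~\ref{B}\\
\hline
\end{tabular}
\caption{Extinction and smoothing for (\ref{P}).}
\end{table}

We write $\|\cdot\|_q$ for the norm of $L^q(\RN)$ and $f(B):=\int_Bf\,dx$.
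Constants denoted by $C$ depend only on $N$, $m$ and $p$.
Let $I:=(-\Delta)^{-p/2}$ be the Riesz potential, whose kernel is $c_{N,p}|x|^{p-N}$.
For $0<R\le\infty$ we define
\begin{equation}\label{E}
E_R(\phi):=\sup_B\frac{1}{\phi(B)}\int_B\left(I[\phi\one_B]\right)^\theta dx,\qquad E_0(\phi):=\lim_{R\downarrow0}E_R(\phi),
\end{equation}
where $B$ runs over the balls of radius at most $R$, and $0/0:=0$.
For a compact set $K$ let
\[
\capa(K):=\inf\left\{\|f\|_{\theta'}^{\theta'}\ \middle|\ f\ge0,\ If\ge1\ \textrm{on}\ K\right\}.
\]
\begin{definition}\label{D}
(i)(Solution) For $\phi\in L^1(\RN)$, the solution is the one given by the contraction semigroup in $L^1(\RN)$.
For $\phi\in L^1_{\rm loc}(\RN)$, it is the increasing limit of the solutions with initial functions $\phi_n:=\min\{\phi,n\}\one_{B(0,n)}$; see \cite{HP85,DH90}.\\
(ii)(Extinction and smoothing times) With $\inf\emptyset:=\infty$, we set
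\[
T_e(\phi):=\inf\{t>0\ |\ u(t)=0\},\qquad T_b(\phi):=\inf\{t>0\ |\ u(t)\in L^\infty(\RN)\}.
\]
(iii)(Supersolution) Let $f\ge0$, $A>0$ and $b\ge0$.
A measurable function $W\ge0$, finite a.e., is an $(A,b)$-supersolution for $f$ if
\begin{equation}\label{super}
If\le W+b\quad\textrm{and}\quad I[W^\theta]\le A(W+b)\quad\textrm{a.e. in}\ \RN.
\end{equation}
\end{definition}
When $b=0$, the function $2W$ is a supersolution of the semilinear integral equation $w=If+2^{-\theta}A^{-1}I[w^\theta]$, which explains the name.
Note that (\ref{super}) persists if $f$ is decreased, or if $A$ or $b$ is increased.

Our first theorem settles the extinction problem.
\begin{theorem}\label{A}
Let $0\le\phi\in L^1_{\rm loc}(\RN)$, $\phi\ne0$.\\
(i)(Criterion) We have
\[
C^{-1}E_\infty(\phi)^\kappa\le T_e(\phi)\le CE_\infty(\phi)^\kappa.
\]
If $q_c>1$, then $T_e(\phi)$ is also comparable to $\left(\sup_K\phi(K)/\capa(K)\right)^{1-\kappa}$.
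In particular, $u$ vanishes in finite time if and only if this supremum is finite.\\
(ii)(Explicit constants) In case (F), let $\Lambda\in(0,\infty]$ be the infimum of the numbers $A$ such that $I[(I\phi)^{1/m}]\le A\,I\phi<\infty$ a.e. Then
\[
\Lambda^m\le T_e(\phi)\le\frac{\Lambda^m}{m^m(1-m)^{2-m}}.
\]
\end{theorem}
\begin{remark}\label{R1}
Let $q_c>1$ and $d:=N-p\theta'$.\\
(i) By the Fefferman-Phong type condition of \cite{SW92}, $E_\infty(\phi)<\infty$ if the quantity $r^{ap\theta'-N}\int_{B(x,r)}\phi^a\,dy$ is bounded for some $a>1$.
For example, $\phi=\sum_{j\ge2}\one_{B(2^je_1,1)}$ leads to extinction, although $\phi\notin L^{q_c,\infty}(\RN)$.\\
(ii) Let $\mu$ be a Cantor-type probability measure with compact support, such that $\mu(B(x,r))$ is comparable to $r^d$ for $x\in\operatorname{supp}\mu$ and $r\le1$.
Each dyadic scale contributes a fixed amount to $\int(I\mu)^\theta dx$, so $I\mu\notin L^\theta_{\rm loc}(\RN)$.
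Mollify $\mu$ at scale $1/j$, translate the result by $2^je_1$, and sum over $j$.
The sum $\phi$ satisfies $\phi(B(x,r))\le Cr^d$ for all balls, but $E_\infty(\phi)=\infty$.
Hence the condition of Proposition~\ref{known}~(ii) does not imply extinction.\\
(iii) In case (F), Pierre~\cite{P87} used the Bessel version of $\capa$ to decide which measures are admissible initial data. That result involves only the null sets of the capacity.\\
(iv) Conditions such as (\ref{E}) and (\ref{super}) are known to characterize the solvability of equations with a source term.
See \cite{BP85,AP91,BrC98,KV99,PV08} for elliptic problems and \cite{BP85,DP26} for the semilinear heat equation.
\end{remark}

The next two theorems concern smoothing.
\begin{theorem}\label{B}
Let $0\le\phi\in L^1(\RN)$. Then
\[
C^{-1}E_0(\phi)^\kappa\le T_b(\phi)\le CE_0(\phi)^\kappa.
\]
Thus $u(t)$ is bounded for all $t>0$ if and only if $E_0(\phi)=0$, and it is unbounded for all $t>0$ if and only if $E_0(\phi)=\infty$.
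\end{theorem}
For $q\ge0$, let $X_q$ be the set of functions $\phi\ge0$ with $\int_{\RN}\phi[\log(e+\phi)]^qdx<\infty$.
\begin{theorem}\label{C}
Let $q_c=1$ and $q_*:=(N-p)/p$.\\
(i)(Smoothing) If $\phi\in X_q$ with $q\ge q_*$, then $u(t)\in L^\infty(\RN)$ for every $t>0$.\\
(ii)(Nonsmoothing) For each $0\le q<q_*$, the function $\phi_0\in X_q$ defined in (\ref{phi0}) has a solution that is unbounded at every time.
\end{theorem}
\begin{remark}
(i) We have $q_*=(N-2)/2$ in case (F) and $q_*=(N-1)/2$ in case (P).
Profiles with logarithmic corrections are familiar at the critical exponent of (F); see \cite{GPV00,V06}.\\
(ii) For the solvability of $\partial_tu=\Delta u+|u|^{2/N}u$, Miyamoto~\cite{M19} showed that the threshold in the same scale is $q=N/2$.
Logarithmic thresholds for the porous medium equation with a source are obtained in \cite{IMS25}.\\
(iii) By comparison, the upper bounds apply to sign-changing integrable data through $|\phi|$.
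We make no claim about lower bounds for such data, or about optimal constants.
\end{remark}

We now describe the method, starting with an analogy.
In \cite{M19}, which builds on \cite{RS13,HI18}, all approximate solutions are dominated by one supersolution of a semilinear integral equation.
That supersolution is obtained from the linear heat flow by Jensen's inequality for $g(s)=s[\log(\rho+s)]^q$.
Problem (\ref{P}) has no source term and no Duhamel formula.
However, its diffusion is sublinear, so the decay of the potential $Iu$ is governed by the superlinear power $\theta$, and (\ref{super}) can play the same role.
In the doubly critical case we construct $W$ by adapting the computation in \cite[Lemma~3.1]{M19}.

In case (F) the potential solves $\partial_tIu=-u^m$, a classical device (see \cite{P82,BV15}), and we compare it with multiples of a supersolution.
In case (P) the potential satisfies no equation.
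We use instead the monotonicity in time of B\'enilan-Crandall~\cite{BC81b} and the elliptic estimate of Kilpel\"ainen-Mal\'y~\cite{KM94}, which together allow us to halve the potential repeatedly.
This works only away from $t=0$.
We cross the initial layer by showing that the time average of $u$ inherits a supersolution from $\phi$.
For the lower bounds we restrict $\phi$ to a ball, and apply Jensen's inequality in time to the corresponding solution.

Section~2 collects known results and relates (\ref{E}) to (\ref{super}).
Section~3 contains the upper bounds.
Section~4 contains the lower bounds and completes the proofs of Theorems~\ref{A} and~\ref{B}.
Theorem~\ref{C} is proved in Section~5.

\section{Preliminaries}
We begin with standard properties of the semigroup; see \cite{BBC75,BC81a,BC81b,BC91,V06}.
\begin{proposition}\label{semi}
Let $u$ be the solution with initial function $0\le\psi\in L^1(\RN)\cap L^\infty(\RN)$.\\
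(i) The semigroup preserves order and is a contraction in $L^1(\RN)$.
Moreover, $u\in C([0,\infty),L^1(\RN))$, and $\|u(t)\|_q$ is nonincreasing for $1\le q\le\infty$.\\
(ii) The function $t\mapsto t^{-\theta'}u(t)$ is nonincreasing.\\
(iii) In case (F), $u$ solves (\ref{P}) in distributions.
For $h>0$ there is a unique $0\le v=J_h\psi\in L^1\cap L^\infty$ with $v-h\Delta v^m=\psi$, and $J_{t/n}^n\psi\to u(t)$ in $L^1(\RN)$.\\
(iv) In case (P), $\nabla u\in L^p(\RN\times(0,\infty))$, and $u$ is locally Lipschitz from $(0,\infty)$ into $L^1\cap L^\infty$.
For a.e.\ $t$, the equation $\partial_tu=\Delta_pu$ holds weakly for all test functions in $W^{1,p}(\RN)\cap L^2(\RN)$.
\end{proposition}
The order-preserving property extends to the solutions of Definition~\ref{D}~(i).
In case (F) we have
\begin{equation}\label{pot}
I[J_h\psi]+h(J_h\psi)^m=I\psi,\qquad Iu(t)+\int_0^tu(s)^mds=I\psi.
\end{equation}
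Indeed, in each identity the difference of the two sides is harmonic and lies in $L^q(\RN)$ for large finite $q$.

Let $\calM$ be the Hardy-Littlewood maximal operator.
For $f\ge0$ we put
\[
I_Rf(x):=c_*\int_0^R\frac{f(B(x,r))}{r^{N-p}}\frac{dr}{r},\qquad
M_Rf(x):=\sup_{0<r\le R}\frac{f(B(x,r))}{r^{N-p}},
\]
where $c_*:=(N-p)c_{N,p}$. Then $I_\infty=I$, $M_Rf\le CIf$, and
\begin{equation}\label{tail}
If\le I_Rf+CR^{p-N}\|f\|_1.
\end{equation}
\begin{proposition}\label{cited}
(i) For $f\ge0$ and $0<R<\infty$, we have $\|I_Rf\|_\theta\le C\|M_Rf\|_\theta$.\\
(ii) Let $1<p<2$ and $0\le F\in L^1\cap L^\infty$.
The finite energy solution $w\in L^{Np/(N-p)}(\RN)$ of $-\Delta_pw=F$ satisfies
\[
0\le w(x)\le C\int_0^\infty\left(\frac{F(B(x,r))}{r^{N-p}}\right)^{\frac{1}{p-1}}\frac{dr}{r}.
\]
(iii) Let $p=2$, let $0\le f\in L^1\cap L^\infty$, and let $w\ge0$ be superharmonic.
If $If\le w$ a.e.\ on $\{f>0\}$, then $If\le w$ in $\RN$.\\
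(iv) If $q_c>1$, then $E_\infty(\phi)$ is comparable to $\left(\sup_K\phi(K)/\capa(K)\right)^{\theta-1}$.
\end{proposition}
Part (i) is the truncated Muckenhoupt-Wheeden inequality \cite[Theorem~3.6.2]{AH96}; the constant is independent of $R$ by scaling.
Part (ii) follows from \cite[Theorem~1.6]{KM94}.
Part (iii) is the domination principle \cite[Theorem~1.27]{L72}.
For (iv), which serves only to restate Theorem~\ref{A}, see \cite{KS86,MV95}.
Since $M_\infty F\le CIF$, in case (P) the estimate in (ii) implies
\begin{equation}\label{KM}
w\le C(IF)^\theta.
\end{equation}

The next lemma is a truncated form of an argument from the theory of trace inequalities; compare \cite{MV95,KV99}.
Here and below, $R^{p-N}\|f\|_1$ is read as $0$ when $R=\infty$.
\begin{lemma}\label{test}
Let $0<R\le\infty$ and $0\le f\in L^1_{\rm loc}(\RN)$, with $f\in L^1(\RN)$ if $R<\infty$.
Suppose that, for all $x$ and all finite $r\in(0,R]$,
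\begin{align}
\left(r^{p-N}f(B(x,r))\right)^{\theta-1}&\le Ar^{-p},\label{T1}\\
\int_{B(x,r)}(I_rf)^\theta dy&\le Af(B(x,4r)).\label{T2}
\end{align}
Then $W:=I_Rf$ is a $(CA,b)$-supersolution for $f$, with $b=CR^{p-N}\|f\|_1$.
\end{lemma}
\begin{proof}
Fix $x$ and let $H(r):=\int_r^Rs^{p-N-1}f(B(x,2s))\,ds$.
Covering $B(x,2s)$ by balls of radius $s$ and using (\ref{T1}), we get $H(r)^{\theta-1}\le CAr^{-p}$.
On $B(x,r)$ we have $W\le I_rf+c_*H(r)$.
Hence, by (\ref{T2}), $W$ is finite a.e.\ and
\[
I_R[W^\theta](x)\le CA\int_0^R\frac{f(B(x,4r))}{r^{N-p}}\frac{dr}{r}+C\int_0^Rr^{p-1}H(r)^\theta dr.
\]
Since $H(r)^\theta=\theta\int_r^RH(s)^{\theta-1}s^{p-N-1}f(B(x,2s))\,ds$, Fubini's theorem bounds the last integral by $CA\int_0^Rs^{p-N-1}f(B(x,2s))\,ds$.
Thus $I_R[W^\theta]\le CAI_{4R}f\le CA\,If$, which proves the lemma for $R=\infty$.
If $R<\infty$, we sum (\ref{T2}) with $r=R$ over a covering of bounded overlap and obtain $\|W^\theta\|_1\le CA\|f\|_1$.
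We conclude by applying (\ref{tail}) to $f$ and to $W^\theta$.
\end{proof}
On a ball $B$ of radius $r$ we have $I[\phi\one_B]\ge C^{-1}r^{p-N}\phi(B)$.
On $B(x,r)$ we have $I_r\phi\le I[\phi\one_{B(x,2r)}]$.
Therefore
\begin{equation}\label{phitest}
\phi\ \textrm{satisfies (\ref{T1}) for $r\le R$ and (\ref{T2}) for $r\le R/2$, with}\ A=CE_R(\phi).
\end{equation}
We also need a converse.
\begin{lemma}\label{conv}
Let $W\in L^\theta(\RN)$ be an $(A,b)$-supersolution for $\phi\in L^1(\RN)$.
Then $f:=\phi+W^\theta/A\in L^1(\RN)$ satisfies $E_0(f)\le4^\theta A$.
\end{lemma}
\begin{proof}
Let $B$ have radius $r$, and let $P:=I[f\one_B]$, so that $P\le2(W+b)$.
Where $W\ge b$ we have $P^\theta\le4^\theta Af$, and elsewhere $P^\theta\le(4b)^{\theta-1}P$.
Since $\int_BP\,dx\le Cr^pf(B)$, it follows that $E_R(f)\le4^\theta A+Cb^{\theta-1}R^p$.
\end{proof}

\section{Extinction and smoothing}
In the lemmas of this section, $u$ is the solution with initial function $0\le\psi\in L^1\cap L^\infty$.
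We first treat case (F).
\begin{lemma}\label{F}
Assume (F), and let $W$ be an $(A,b)$-supersolution for $\psi$.
Set $T:=m^{-m}(1-m)^{m-2}A^m$. Then
\[
Iu(T)\le\frac{b}{1-m}\qquad\textrm{and}\qquad\|u(2T)\|_\infty\le C(b/T)^\theta.
\]
\end{lemma}
\begin{proof}
We define
\[
c:=\frac{m}{(1-m)A},\quad f:=\psi+cW^\theta,\quad V:=If,\quad \beta:=\frac{b}{1-m},\quad\gamma:=(1-m)c^m.
\]
By (\ref{super}), $V\le(1+cA)(W+b)=W/(1-m)+\beta$. Hence
\begin{equation}\label{F1}
f^m\ge c^mW\ge\gamma(V-\beta).
\end{equation}
Let $h:=T/n$ and $v_k:=J_h^k\psi$.
Define $a_k\in(0,1]$ by $a_0=1$ and $a_{k+1}+h\gamma a_{k+1}^m=a_k$.
We claim that
\begin{equation}\label{F2}
Iv_k\le a_kV+(1-a_k)\beta.
\end{equation}
This is clear for $k=0$.
Assume it for $k$, and put $v:=v_{k+1}$ and $\bar v:=a_{k+1}f$.
By (\ref{pot}) and (\ref{F1}),
\begin{align*}
Iv+hv^m&\le a_{k+1}V+(1-a_{k+1})\beta+(a_k-a_{k+1})(V-\beta)\\
&\le I\bar v+(1-a_{k+1})\beta+h\bar v^m.
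\end{align*}
It follows that
\[
I[(v-\bar v)_+]\le I[(\bar v-v)_+]+(1-a_{k+1})\beta\quad\textrm{a.e.\ on}\ \{v>\bar v\}.
\]
By Proposition~\ref{cited}~(iii) this holds everywhere, which gives (\ref{F2}) for $k+1$.

The numbers $a_k$ form the implicit Euler scheme for $a'=-\gamma a^m$, $a(0)=1$.
The solution of this equation vanishes at the time $1/((1-m)\gamma)=T$, so $a_n\to0$ as $n\to\infty$.
Proposition~\ref{semi}~(iii) and Fatou's lemma give $Iu(T)\le\beta$.
Finally, by Proposition~\ref{semi}~(ii) and (\ref{pot}),
\[
T2^{-m\theta'}u(2T)^m\le\int_T^{2T}u(s)^mds\le Iu(T)\le\beta.\qedhere
\]
\end{proof}

We turn to case (P). For a given $t>0$ we write $\bu:=t^{-1}\int_0^tu(s)\,ds$.
\begin{lemma}\label{iter}
Assume (P). There is $\e_0=\e_0(N,p)>0$ such that, if $\bu$ has an $(\e_0t^\theta,b)$-supersolution, then $\|u(2t)\|_\infty\le C(b/t)^\theta$.
\end{lemma}
\begin{proof}
For $t\le\tau\le2t$ let $v(\tau):=(t/\tau)^{\theta'}u(\tau)$.
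Then $\partial_\tau v\le0$ by Proposition~\ref{semi}~(ii). For a.e.\ $\tau$,
\begin{equation}\label{I1}
-\Delta_pv=-\frac{\tau}{t}\left(\partial_\tau v+\frac{\theta'}{\tau}v\right)\le-2\partial_\tau v.
\end{equation}
Let $\lambda\ge0$, and put
\[
F:=-2\one_{\{v>\lambda\}}\partial_\tau v=-2\partial_\tau(v-\lambda)_+ .
\]
For a.e.\ $\tau$ we have $0\le F\in L^1\cap L^\infty$, and we let $w$ be as in Proposition~\ref{cited}~(ii).
The function $(v-\lambda-w)_+$ belongs to $W^{1,p}\cap L^2$ and vanishes outside $\{v>\lambda\}$.
Testing (\ref{I1}) and $-\Delta_pw=F$ with it, we obtain $v-\lambda\le w$ from the strict monotonicity of $-\Delta_p$.
By (\ref{KM}), $(v-\lambda)_+^\kappa\le C\,IF$.
We integrate in $\tau$ and use the monotonicity of $v$. This gives
\begin{equation}\label{I2}
(v(\tau+\delta)-\lambda)_+\le C\left(\frac{I[(v(\tau)-\lambda)_+]}{\delta}\right)^\theta
\quad\textrm{for}\ t\le\tau<\tau+\delta\le2t.
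\end{equation}

Let $A:=\e_0t^\theta$, let $W$ be the supersolution, and set $a_k:=2^{-k}(1+\theta')$.
We construct $\tau_k\in[t,2t]$ and $\lambda_k\ge0$ such that
\begin{equation}\label{I3}
I[(v(\tau_k)-\lambda_k)_+]\le a_k(W+b).
\end{equation}
Proposition~\ref{semi}~(ii) gives $v(t)=u(t)\le(1+\theta')\bu$, so we can start with $\tau_0=t$ and $\lambda_0=0$.
If (\ref{I3}) holds, then (\ref{I2}) yields
\[
v(\tau_k+\delta)\le\lambda_k+C_1(a_k/\delta)^\theta(W^\theta+b^\theta),
\]
where $C_1=C_1(N,p)$. We choose
\[
\delta_k:=(2C_1Aa_k^{\theta-1})^\kappa,\qquad\tau_{k+1}:=\tau_k+\delta_k,\qquad\lambda_{k+1}:=\lambda_k+a_{k+1}b^\theta/A.
\]
Since $\sum_k\delta_k\le C\e_0^\kappa t$, all the $\tau_k$ lie in $[t,2t]$ when $\e_0$ is small.
With this choice,
\begin{equation}\label{I4}
(v(\tau_{k+1})-\lambda_{k+1})_+\le a_{k+1}W^\theta/A,
\end{equation}
and (\ref{super}) gives (\ref{I3}) for $k+1$.
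Since $v(2t)\le v(\tau_{k+1})$, letting $k\to\infty$ in (\ref{I4}) shows that $v(2t)\le a_0b^\theta/A$.
\end{proof}

To produce a supersolution for $\bu$, we estimate the mass that can enter a small ball from far away.
\begin{lemma}\label{local}
Assume (P). For $x\in\RN$ and $0<\rho\le r/2$,
\[
\bu(B(x,\rho))\le\psi(B(x,r))+C\rho^N\min\left\{\left(\frac{t}{r^p}\right)^{\theta'},\ \frac{t}{r^{N+p}}\int_{B(x,r)}\bu^\kappa dy\right\}.
\]
\end{lemma}
\begin{proof}
Write $B_s:=B(x,s)$, and let $z$ be the solution with initial function $\psi\one_{\RN\setminus B_r}$.
Then $z\le u$, and $\|u(s)-z(s)\|_1\le\psi(B_r)$ for all $s$.
It therefore suffices to bound $H(r/2)$ by a constant times the minimum, where $H(\sigma)$ is the essential supremum of $z$ on $B_\sigma\times(0,t)$.
We use De Giorgi's iteration, as in \cite[Chapter~V]{D93}.

Let $r/2\le\sigma<\sigma'\le r$, $d:=\sigma'-\sigma$ and $k>0$. Put
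\[
\sigma_j:=\sigma+2^{-j}d,\qquad k_j:=(1-2^{-j})k,\qquad Y_j:=\int_0^t\!\!\int_{B_{\sigma_j}}(z-k_j)_+^p.
\]
Let $\zeta$ be a cutoff between $B_{\sigma_{j+1}}$ and $B_{\sigma_j}$ with $|\nabla\zeta|\le C2^j/d$, and let $f:=(z-k_j)_+\zeta$.
We test the equation with $(z-k_j)_+\zeta^p$.
Since $z(0)=0$ in $B_r$ and $\zeta^2\le\zeta^p$, we get
\[
\sup_{0<s<t}\int f^2dy+\int_0^t\!\!\int|\nabla f|^p\le C2^{jp}d^{-p}Y_j.
\]
The parabolic Sobolev inequality \cite[Proposition~I.3.1]{D93} gives
\[
\int_0^t\!\!\int f^{p+2p/N}\le C(2^{jp}d^{-p}Y_j)^{1+p/N}.
\]
Hence $Y_{j+1}\le C^{j+1}(k^2d^{N+p})^{-p/N}Y_j^{1+p/N}$, and $Y_j\to0$ if $k^2d^{N+p}\ge CY_0$.
We have shown that
\[
H(\sigma)^2\le Cd^{-N-p}\int_0^t\!\!\int_{B_{\sigma'}}z^p.
\]
The last integral is at most $Cr^NtH(\sigma')^p$.
By Jensen's inequality in time, it is also at most $H(\sigma')\,t\int_{B_r}\bu^\kappa dy$.
Young's inequality now gives the two estimates
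\begin{align*}
H(\sigma)&\le\tfrac12H(\sigma')+C(d^{-N-p}r^Nt)^{\theta'},\\
H(\sigma)&\le\tfrac12H(\sigma')+Cd^{-N-p}\,t\int_{B_r}\bu^\kappa dy.
\end{align*}
As $H$ is bounded, the standard iteration lemma \cite[Lemma~6.1]{G03} removes the term $\frac12H(\sigma')$ from each of them, and the lemma follows.
\end{proof}

\begin{lemma}\label{start}
Assume (P). Let $0<R\le\infty$ and $\psi\le\phi$, with $\phi\in L^1(\RN)$ if $R<\infty$.
There is $C_2=C_2(N,p)$ such that, if $t\ge C_2E_R(\phi)^\kappa$, then $\bu$ has an $(\e_0t^\theta,b)$-supersolution with $b=CR^{p-N}\|\phi\|_1$.
\end{lemma}
\begin{proof}
Let $E:=E_R(\phi)$, $f:=\phi+\bu$ and $L\ge4$.
Until $L$ is fixed, constants that depend on $L$ are denoted by $C_L$.
We verify (\ref{T1}) and (\ref{T2}) for $f$ at the scales $r\le R/L$.

We use the first bound of Lemma~\ref{local} with the radii $r$ and $Lr$.
Together with (\ref{phitest}), it gives (\ref{T1}) with the constant
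\[
A_1:=C_LE+CL^{-p\theta}t^\theta.
\]
For (\ref{T2}) we split $I_rf$ at the scale $r/L$.
By H\"older's inequality and (\ref{T1}),
\[
\left(I_rf(y)-I_{r/L}f(y)\right)^\theta\le C(\log L)^{\theta-1}A_1\int_{r/L}^r\frac{f(B(y,\rho))}{\rho^N}\frac{d\rho}{\rho}.
\]
The integral of the right-hand side over $y\in B(x,r)$ is at most $C(\log L)^\theta A_1f(B(x,2r))$.

To estimate $I_{r/L}f$, we apply Proposition~\ref{cited}~(i) to $f\one_{B(x,2r)}$ and obtain
\[
\int_{B(x,r)}(I_{r/L}f)^\theta dy\le C\int_{B(x,3r)}(M_{r/L}f)^\theta dy.
\]
Let $B:=B(x,4r)$.
The second bound of Lemma~\ref{local}, with the radii $\rho$ and $L\rho\le r$, shows that
\[
M_{r/L}f\le C_LI[\phi\one_B]+CL^{-p}t\,\calM[\bu^\kappa\one_B]\quad\textrm{in}\ B(x,3r).
\]
Since $4r\le R$ and $\calM$ is bounded on $L^\theta(\RN)$, we deduce that
\[
\int_{B(x,r)}(I_{r/L}f)^\theta dy\le C_LE\,\phi(B)+CL^{-p\theta}t^\theta\,\bu(B).
\]
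Thus (\ref{T1}) and (\ref{T2}) hold with the constant $C_LE+C(\log L)^\theta L^{-p\theta}t^\theta$.
Choosing first $L$ and then $C_2$ large, we make this an arbitrarily small multiple of $t^\theta$.
Lemma~\ref{test}, with $R/L$ in place of $R$, gives the required supersolution for $f$, and hence for $\bu\le f$.
\end{proof}

\begin{proposition}\label{upper}
Let $0<R\le\infty$ and $0\le\phi\in L^1_{\rm loc}(\RN)$, with $\phi\in L^1(\RN)$ if $R<\infty$.
If $t>0$ and $t\ge CE_R(\phi)^\kappa$, then the solution of (\ref{P}) satisfies
\[
\|u(t)\|_\infty\le C\left(\frac{R^{p-N}\|\phi\|_1}{t}\right)^\theta.
\]
For $R=\infty$ this means that $u(t)=0$.
\end{proposition}
\begin{proof}
It is enough to prove the estimate for each initial function $\psi=\phi_n$.
In case (F), by (\ref{phitest}) and Lemma~\ref{test}, $\phi$ has an $(A,CR^{p-N}\|\phi\|_1)$-supersolution for every positive $A\ge CE_R(\phi)$.
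We apply Lemma~\ref{F} with $A$ chosen so that $2T=t$.
In case (P) we apply Lemmas~\ref{start} and~\ref{iter} at the time $t/2$.
\end{proof}

\section{Nonextinction and nonsmoothing}
The first lemma shows that mass can leave a ball only if the solution is large, on average, near that ball.
\begin{lemma}\label{out}
There is $\gamma=\gamma(m,p)\in(0,1)$ with the following property.
Let $z$ be the solution with initial function $0\le\psi\in L^1\cap L^\infty$, and let $\bz:=t^{-1}\int_0^tz(s)\,ds$.
Then, for every $\rho>0$,
\[
M_\rho\psi\le C\rho^p\calM[z(t)]+Ct\left(\calM[\bz^\gamma]\right)^{\kappa/\gamma}.
\]
\end{lemma}
\begin{proof}
Fix $x$ and $r\le\rho$, and let $B:=B(x,2r)$.
Let $\zeta$ be a smooth cutoff between $B(x,r)$ and $B$, with $r|\nabla\zeta|+r^2|\Delta\zeta|\le C$.
Take any $a>0$ such that $a^\gamma\ge|B|^{-1}\int_B\bz^\gamma dy$, where $\gamma$ is chosen below.
By Jensen's inequality, $\int_0^t\!\int_Bz^\gamma\le t|B|a^\gamma$.
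Put
\[
D:=\int_Bz(t)\,dy,\qquad Y:=tr^{N-p}a^\kappa.
\]
It suffices to prove that
\begin{equation}\label{O1}
\psi(B(x,r))\le C(D+Y).
\end{equation}
In case (F) we take $\gamma=m$, and (\ref{O1}) follows by testing the equation with $\zeta$.

In case (P) we fix $\beta\in(0,p-1)$ such that $\gamma:=(1+\beta)(p-1)<1$, and we test with $(z+a)^{-\beta}\zeta^p$.
The primitive $\int_0^z(s+a)^{-\beta}ds$ lies between $0$ and $a^{-\beta}z$.
Therefore Young's inequality gives
\begin{align*}
X:=\int_0^t\!\!\int\frac{|\nabla z|^p\zeta^p}{(z+a)^{1+\beta}}
&\le Ca^{-\beta}D+Cr^{-p}\int_0^t\!\!\int_B(z+a)^{p-1-\beta}\\
&\le Ca^{-\beta}(D+Y),
\end{align*}
where we used $0<p-1-\beta<\gamma$.
By H\"older's inequality,
\begin{align*}
\frac1r\int_0^t\!\!\int|\nabla z|^{p-1}\zeta^{p-1}
&\le X^{\frac{p-1}{p}}\left(r^{-p}\int_0^t\!\!\int_B(z+a)^\gamma\right)^{\frac1p}\\
&\le C\left(a^{-\beta}(D+Y)\right)^{\frac{p-1}{p}}\left(a^{\beta(p-1)}Y\right)^{\frac1p}\le C(D+Y).
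\end{align*}
Testing the equation with $\zeta^p$ now gives (\ref{O1}).
\end{proof}

\begin{proposition}\label{lower}
Let $0\le\phi\in L^1_{\rm loc}(\RN)$. For $t>0$ and $0<R<\infty$,
\[
E_R(\phi)\le C\left(t^\theta+R^{p\theta}\|u(t)\|_\infty^{\theta-1}\right).
\]
\end{proposition}
\begin{proof}
Let $B$ be a ball of radius $r\le R$, let $\psi:=\phi_n\one_B$, and let $z$ be the corresponding solution.
By Proposition~\ref{semi}~(i),
\[
\|\bz\|_1\le\phi(B),\qquad\|z(t)\|_\theta^\theta\le\|u(t)\|_\infty^{\theta-1}\phi(B).
\]
Since $\psi$ is supported in $B$, we have $I\psi\le CI_{4r}\psi$ on $B$.
We use Proposition~\ref{cited}~(i), Lemma~\ref{out}, and the boundedness of $\calM$ on $L^\theta$ and on $L^{1/\gamma}$. This gives
\[
\int_B(I\psi)^\theta dx\le C\|M_{4r}\psi\|_\theta^\theta\le Cr^{p\theta}\|z(t)\|_\theta^\theta+Ct^\theta\|\bz\|_1.
\]
The conclusion follows on letting $n\to\infty$.
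\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
(i) The upper bound is Proposition~\ref{upper} with $R=\infty$.
If $u(t)=0$, then letting $R\to\infty$ in Proposition~\ref{lower} gives $E_\infty(\phi)\le Ct^\theta$, which is the lower bound.
The capacity form follows from Proposition~\ref{cited}~(iv), since $(\theta-1)\kappa=1-\kappa$.

(ii) If $A>\Lambda$, then $W=I\phi$ is an $(A,0)$-supersolution for every $\phi_n$.
Lemma~\ref{F} gives the upper bound.
Conversely, let $u(t)=0$.
By (i) we have $E_\infty(\phi)<\infty$, so $I\phi<\infty$ a.e.\ by (\ref{phitest}) and Lemma~\ref{test}.
Let $u_n$ be the solution with initial function $\phi_n$.
By (\ref{pot}), $I\phi_n=\int_0^tu_n^m\,ds$ and $Iu_n(s)\le I\phi_n$.
Jensen's inequality yields
\[
I[(I\phi_n)^\theta]\le t^{\theta-1}\int_0^tIu_n(s)\,ds\le t^\theta I\phi_n.
\]
By monotone convergence, $\Lambda\le t^\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
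Proposition~\ref{upper} gives $T_b(\phi)\le CE_R(\phi)^\kappa$ for every $R>0$.
If $u(t)$ is bounded, then letting $R\downarrow0$ in Proposition~\ref{lower} gives $E_0(\phi)\le Ct^\theta$.
The last assertion follows, because a solution that is bounded at one time stays bounded.
\end{proof}

\section{The doubly critical case}
In this section $q_c=1$. Then $\theta=N/(N-p)$, and
\begin{equation}\label{crit}
(N-p)(\theta-1)=p,\qquad q_*(\theta-1)=1.
\end{equation}
Let $S(s)$ be the heat semigroup. Recall that $I=\Gamma(p/2)^{-1}\int_0^\infty s^{p/2-1}S(s)\,ds$ and $\|S(s)f\|_\infty\le Cs^{-N/2}\|f\|_1$.
As in \cite{M19}, we estimate all but one factor of a power in $L^\infty$, and apply the semigroup law to the remaining factor.
\begin{lemma}\label{jensen}
Let $\phi\in X_{q_*}$.
For every $A>0$ there are $b\ge0$ and an $(A,b)$-supersolution $W\in L^\theta(\RN)$ for $\phi$.
\end{lemma}
\begin{proof}
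Write $q:=q_*$ and $g(y):=y[\log(e+y)]^q$.
This function is increasing and convex on $[0,\infty)$ \cite[Lemma~2.5]{M19}.
Let $G:=g(\phi)\one_{\{\phi>n\}}$ and $\eta:=\|G\|_1$.
Then $\eta\to0$ as $n\to\infty$.
For $0<s<1/e$ put $\ell(s):=-\log s$ and $k(s):=s^{p/2-1}\ell(s)^{-q}$.

If $y>s^{-p/4}$, then $y\le C\ell(s)^{-q}g(y)$.
Hence Jensen's inequality gives
\[
S(s)\phi\le n+g^{-1}(S(s)G)\le n+s^{-p/4}+C\ell(s)^{-q}S(s)G.
\]
We multiply by $s^{p/2-1}$ and integrate, using $S(s)\phi\le Cs^{-N/2}\|\phi\|_1$ for $s\ge1/e$.
The result is
\begin{equation}\label{J1}
I\phi\le C_3W_0+C(n+1+\|\phi\|_1),\qquad W_0:=\int_0^{1/e}k(s)S(s)G\,ds.
\end{equation}

For $s<\sigma<1/e$ we have $\ell(s)/\ell(\sigma)\le1+\log(\sigma/s)$. Therefore
\[
\int_s^{1/e}k(\sigma)\|S(\sigma)G\|_\infty d\sigma\le C\eta s^{(p-N)/2}\ell(s)^{-q}.
\]
Using (\ref{crit}), we obtain
\begin{align*}
W_0^\theta&=\theta\int_0^{1/e}k(s)S(s)G\left(\int_s^{1/e}k(\sigma)S(\sigma)G\,d\sigma\right)^{\theta-1}ds\\
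&\le C\eta^{\theta-1}\int_0^{1/e}\frac{S(s)G}{s\,\ell(s)^{q+1}}\,ds.
\end{align*}
In particular, $W_0\in L^\theta(\RN)$.
By the semigroup law,
\[
I[W_0^\theta]\le C\eta^{\theta-1}\int_0^\infty K(\tau)S(\tau)G\,d\tau,\qquad
K(\tau):=\int_0^{\min\{\tau,1/e\}}\frac{(\tau-s)^{p/2-1}}{s\,\ell(s)^{q+1}}\,ds.
\]
For $\tau<1/e$, we split the last integral at $s=\tau/2$ and find
\[
K(\tau)\le C\tau^{p/2-1}\left(\ell(\tau)^{-q}+\ell(\tau)^{-q-1}\right)\le Ck(\tau).
\]
For $\tau\ge1/e$, splitting at $s=1/(2e)$ gives $K(\tau)\le C\tau^{p/2-1}$.
Consequently,
\begin{equation}\label{J2}
I[W_0^\theta]\le C\eta^{\theta-1}(W_0+\eta).
\end{equation}
By (\ref{J1}) and (\ref{J2}), $W:=C_3W_0$ has the required properties if we choose first $n$ and then $b$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
(i) Since $X_q\subset X_{q_*}$, Lemmas~\ref{jensen} and~\ref{conv} provide, for each $A>0$, an integrable function $f\ge\phi$ with $E_0(f)\le4^\theta A$.
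By comparison and Theorem~\ref{B}, $T_b(\phi)\le T_b(f)\le CA^\kappa$.
As $A$ is arbitrary, $T_b(\phi)=0$.

(ii) Choose $\beta\in(q,q_*)$, and define
\begin{equation}\label{phi0}
\phi_0(x):=|x|^{-N}(-\log|x|)^{-1-\beta}\one_{\{|x|<1/e\}}(x).
\end{equation}
On its support $\log(e+\phi_0)\le C(-\log|x|)$, so $\phi_0\in X_q$ because $\beta>q$.
Let $B:=B(0,r)$ with $r<1/e$. In what follows, $c>0$ is independent of $r$.
The mass $\phi_0(B)$ is a constant multiple of $(-\log r)^{-\beta}$.
For $y\in B$,
\[
I[\phi_0\one_B](y)\ge c|y|^{p-N}\phi_0(B(0,|y|))\ge c|y|^{p-N}(-\log|y|)^{-\beta}.
\]
Since $(N-p)\theta=N$, it follows that
\[
\frac{1}{\phi_0(B)}\int_B(I[\phi_0\one_B])^\theta dy
\ge c(-\log r)^\beta\int_{r^2}^r\frac{d\rho}{\rho(-\log\rho)^{\beta\theta}}
\ge c(-\log r)^{1-\beta(\theta-1)}.
\]
By (\ref{crit}) we have $\beta(\theta-1)<1$, so the right-hand side tends to infinity as $r\downarrow0$.
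Thus $E_0(\phi_0)=\infty$, and Theorem~\ref{B} gives $T_b(\phi_0)=\infty$.
\end{proof}

\end{document}
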